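\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\def\Z{\mathbb{Z}}\def\F{\mathbb{F}}\def\Gm{\mathbb{G}_m}\def\bbT{\mathbb{T}}
\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}\def\cS{\mathcal{S}}\def\cY{\mathcal{Y}}
\def\bfq{\mathbf{q}}\def\bfG{\mathbf{G}}\def\hG{\widehat{G}}\def\hT{\widehat{T}}
\def\lan{\langle}\def\ran{\rangle}\def\iso{\stackrel{\sim}{\longrightarrow}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Adm}{Adm}\DeclareMathOperator{\IndCoh}{IndCoh}

\newtheorem{Th}[subsubsection]{Theorem}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lem}[subsubsection]{Lemma}
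\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Pt}[subsubsection]{}

\title{\textbf{Generic and Mod $p$ Kazhdan--Lusztig Theory\\ on Moduli of Breuil--Kisin Modules}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bfG$ be a split reductive group, with connected center and simply connected derived group, over a local field $F$ of residue characteristic $p$. We prove that the structure sheaf of the stack of Breuil--Kisin modules for the dual group has no higher cohomology, and we determine its sections. The field $F$, the prime $p$, the Hodge type and the tame inertial type are arbitrary. In minimal regular weight, the cohomology is the Bernstein subalgebra or the center of the pro-$p$ Iwahori--Hecke algebra, according to the level. For $GL_2$ over any $p$-adic field, we deduce a fully faithful embedding of the derived category of all pro-$p$ Iwahori--Hecke modules, modulo any power of $p$, into ind-coherent sheaves on stacks of Breuil--Kisin modules.
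\end{abstract}

\tableofcontents

\section{Introduction}

Fix a non-archimedean local field $F$, with residue field $\F_q$ of characteristic $p$, and a split connected reductive group $\bfG$ over $F$. We assume that the center of $\bfG$ is connected and that its derived group is simply connected, as for $GL_n$, $GSp_{2n}$ or $E_8$. Write $\hG\supset\hT$ for the dual group and torus, and $\cH^{(1)}(\bfq)$ for Vign\'eras' generic pro-$p$ Iwahori--Hecke algebra over $\Z[\bfq]$.

\vskip5pt

Over the complex numbers, Kazhdan and Lusztig \cite{KL87} parametrize the simple Iwahori--Hecke modules by Langlands parameters. Their theorem has a version in families. The center of the Hecke algebra consists of functions on the stack of parameters, and the algebra is the derived endomorphism ring of a coherent sheaf on that stack. This was conjectured by Hellmann \cite{He23} and Zhu \cite{Zh20b}, and proved by Ben-Zvi, Chen, Helm and Nadler \cite{BCHN}.

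\vskip5pt

In characteristic $p$ the parameter $\bfq$ vanishes. P\'epin and Schmidt \cite{PS} found that the dual group should then be replaced by its Vinberg monoid, and for $GL_2$ they parametrized the simple Hecke modules by its fiber at $\bfq=0$. See \cite{Zh20a,Sch} for the role of the monoid in general. Their aim is a Langlands correspondence, so one wants to know what the monoid has to do with Galois representations. We give an answer in families: the spectrum of the center is the \emph{derived affinization} of a moduli stack of integral Hodge theory.

\vskip5pt

Let $\cO$ be a large enough ring of $p$-adic integers if $F$ has characteristic $0$, and let $\cO=\overline{\F}_q[[\bfq]]$ otherwise. Let $\varpi$ be a uniformizer of $\cO$. A tame inertial type $\tau$ and a Hodge type $\lambda$ define a $\varpi$-adic formal stack $Y^{\lambda,\tau}_P$ of Breuil--Kisin modules with $\hG$-structure. In characteristic $p$ these are local shtukas, and $\bfq$ is the position of the leg. There is also a version $Y^{\lambda,\tau}_I$ with Iwahori level structure. A subscript $m\geq 1$ will denote reduction modulo $\varpi^m$. The basic result is a \emph{vanishing theorem}.

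\vskip5pt

{\bf Theorem A.} (cf.\ \ref{main}) {\it Let $Q\in\{I,P\}$. For all $F$, $\lambda$, $\tau$ and $m$,
$$H^i(Y^{\lambda,\tau}_{Q,m},\cO_Y)=0\quad\text{for }i>0,$$
and $H^0(Y^{\lambda,\tau}_{Q,m},\cO_Y)$ is free over $\cO/\varpi^m$, with an explicit basis of normalized traces of the crystalline Frobenius.}

\vskip5pt

For $GL_n$ over a $p$-adic field, Lee \cite{Lee} constructed functions of this kind and matched them with Hecke operators. He, and Hjelle, Jaburi, Knak, Lee and Wang \cite{HJKLW}, also computed the functions on generic components of the Emerton--Gee stack. What is new in Theorem A is that there are no other functions and no higher cohomology, for general groups and with no genericity hypothesis.

\vskip5pt

Let $\cH$ be the base change of $\cH^{(1)}(\bfq)$ to $\cO$, where $\bfq\mapsto q$ if $F$ has characteristic $0$. It is a product of components $\cH^\gamma$, indexed by the Weyl orbits $\gamma$ of characters $\chi$ of the finite torus. Its Bernstein subalgebra is a product of components $\cA^\chi$. Each $\chi$ defines a tame type. Let $\eta$ be the minimal regular Hodge type. The second result is the Galois form of the \emph{Bernstein and Satake isomorphisms}.

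\vskip5pt

{\bf Theorem B.} (cf.\ \ref{BS}, \ref{fibers}) {\it For $\chi\in\gamma$ there are isomorphisms of algebras
$$\cA^\chi_m\iso R\Gamma(Y^{\eta,\chi}_{I,m},\cO_Y),\qquad Z(\cH^\gamma)_m\iso R\Gamma(Y^{\eta,\chi}_{P,m},\cO_Y).$$
The resulting morphism $Y^{\eta,\chi}_{P,m}\to\Spec Z(\cH^\gamma)_m$ has non-empty connected fibers over closed points, and pullback along it is fully faithful on perfect complexes.}

\vskip5pt

Now take $\bfG=GL_2$ and $F$ of characteristic $0$. For odd $p$, the stack $Y_P^{\eta,\chi}$ is the one used by Caraiani, Emerton, Gee and Savitt \cite{CEGS} to resolve the moduli of potentially Barsotti--Tate representations. We call it $\cY^\gamma$ when $|\gamma|=2$. When $|\gamma|=1$, we define $\cY^\gamma$ by adding a monodromy operator and dividing by its rescaling. The third result is a \emph{categorical Langlands correspondence for Hecke modules}.

\vskip5pt

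{\bf Theorem C.} (cf.\ \ref{cat}) {\it Let $\bfG=GL_2$, let $F$ be any finite extension of $\mathbb{Q}_p$, and let $\gamma$ be any orbit. There is a coherent sheaf $\cS^\gamma$ on $\cY^\gamma_m$ with $\REnd(\cS^\gamma)=\cH^\gamma_m$. It defines a fully faithful functor
$$D(\cH_m^\gamma)\longrightarrow\IndCoh(\cY^\gamma_m).$$}

For $m=1$ this covers every mod $p$ Hecke module, including the supersingular ones. For $F=\mathbb{Q}_p$, Dotto, Emerton and Gee \cite{DEG} have a categorical correspondence for the smooth representations of the group itself.

\vskip5pt

These results have two limits. First, in higher rank we realize the commutative algebras of Theorem B, but not all of $\cH$. Moreover, if $F$ is $p$-adic and $\lambda$ is not minuscule, a Breuil--Kisin module only gives a representation of the Galois group of a Kummer tower over $F$. Second, Theorem C is not the conjecture of Emerton, Gee and Hellmann \cite{EGH}, which involves the derived Hecke algebra and the whole Emerton--Gee stack.

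\vskip5pt

The proof takes place at $\bfq=0$. There the stack is the quotient of an admissible locus in the loop group by Frobenius-twisted conjugation. The admissible locus commutes with the affine Demazure functors, and this forces it to act as the identity on weights of maximal norm. We then degenerate the Frobenius to its restriction to the torus, after which only those weights contribute. The commutation property is an elementary analogue of the centrality theorems of Gaitsgory \cite{Ga01} and Cass \cite{Ca21}. Filtering by the norm of the weights goes back to van der Kallen \cite{vdK}. The degeneration replaces the straightening of twisted conjugation in \cite{PR09,LLLM}, which needs a deep congruence subgroup or a generic type.

\vskip5pt

{\it Notation:} We put $k=\overline{\F}_q$ and $\Lambda=X^*(\hT)$. We write $W_0$ for the finite Weyl group and fix a $W_0$-invariant Euclidean norm on $\Lambda\otimes\mathbb{R}$. We fix a cocharacter $\eta$ of $\hT$ with $\lan\alpha,\eta\ran=1$ for all simple roots $\alpha$ of $\hG$. Our hypotheses on $\bfG$ ensure that $\eta$ exists and that $\hG$ has simply connected derived group. For $GL_2$ we take $\eta=(1,0)$.

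If $F$ has characteristic $0$, let $e$ and $f$ be its ramification index and residue degree, and put $r=p$. Let $\cO$ be the ring of integers of a finite extension of $W(k)[1/p]$ containing all conjugates of $F$. The Eisenstein polynomial of a uniformizer of $F$ has images
$$\cE_j(v)=\prod_{i=1}^e(v-\pi_{j,i})\in\cO[v],\qquad j\in\Z/f,$$
under the embeddings $W(\F_q)\to\cO$, which we order cyclically by Frobenius. If $F$ has characteristic $p$, put $e=f=1$, $r=q$, $\cO=k[[\bfq]]$, $\pi_{0,1}=\bfq$ and $\cE_0=v-\bfq$. In both cases $r^f=q$, and the image of $\bfq$ in $\cO$ is a unit multiple of $\prod_{j,i}\pi_{j,i}$.

\section{The Hecke algebra and the Vinberg monoid}

\subsection{The Bernstein subalgebra and the center}

\begin{Pt}
Let $\bbT=\Lambda\otimes\F_q^\times$ be the finite torus, and let $\ell$ be the length function of the Iwahori--Weyl group of $\bfG$.
\end{Pt}

\begin{Th}[Vign\'eras {\cite[Th.~2.10]{V16}, \cite[Th.~1.3]{V14}}]\label{Vig}
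The algebra $\cH$ contains a commutative subalgebra $\cO[\bbT]\otimes_\cO\cA$, where $\cA$ has an $\cO$-basis $(E(\mu))_{\mu\in\Lambda}$ with
$$E(\mu)E(\mu')=\bfq^{(\ell(\mu)+\ell(\mu')-\ell(\mu+\mu'))/2}E(\mu+\mu').$$
The center of $\cH$ is the ring of $W_0$-invariants of this subalgebra, where $y\in W_0$ sends $E(\mu)$ to $E(y\mu)$.
\end{Th}

\begin{Pt}\label{Vin}
For $\mu\in\Lambda$ and a cocharacter $\lambda$ of $\hT$, set
$$n(\mu,\lambda):=-\min_{y\in W_0}\lan\mu,y\lambda\ran .$$
This is a convex $W_0$-invariant function of $\mu$. Since $n(\mu,\eta)-\ell(\mu)/2$ is linear in $\mu$, the rule $E(\mu)\mapsto\bfq^{n(\mu,\eta)}e^\mu$ is a $W_0$-equivariant ring isomorphism
$$\cA\iso\bigoplus_{\mu\in\Lambda}\cO\,\bfq^{n(\mu,\eta)}e^\mu\ \subset\ \cO[1/\varpi][\Lambda].$$
The target is the coordinate ring of the diagonal Vinberg monoid over $\cO$. For $GL_2$ this is the generic Bernstein isomorphism of \cite{PS}.

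The characters $\chi:\bbT\to\cO^\times$ split $\cO[\bbT]\otimes\cA$ into copies $\cA^\chi$ of $\cA$. Their orbits $\gamma$ split $\cH$ into components $\cH^\gamma$. For $\chi\in\gamma$ with stabilizer $W_\chi$, projection to $\cA^\chi$ identifies $Z(\cH^\gamma)$ with $\cA^{W_\chi}$.
\end{Pt}

\subsection{The components for $GL_2$}

\begin{Pt}\label{GL2}
Let $\bfG=GL_2$ and let $F$ have characteristic $0$. If $\gamma$ is \emph{regular}, that is $|\gamma|=2$, then $\cH^\gamma\simeq\Mat_2(Z(\cH^\gamma))$ by \cite[Cor.~2.3]{V04}; see also \cite[\S3.3]{PS}.

If $\gamma$ is \emph{non-regular}, then $\cH^\gamma$ is generated by $S$ and $U^{\pm1}$, with relations $S^2=(q-1)S+q$ and $U^2S=SU^2$. Its center is $Z=\cO[z_1,z_2^{\pm1}]$, where
$$z_1=U(S-q+1)+SU,\qquad z_2=U^2,$$
and $1,S,U,SU$ is a basis over $Z$ \cite[\S4]{PS}. Under \ref{Vin}, we have $z_1=e^{(1,0)}+e^{(0,1)}$ and $z_2=q^{-1}e^{(1,1)}$. Put
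$$\Delta:=z_1^2-(q+1)^2z_2.$$
\end{Pt}

\begin{Lem}\label{order}
For non-regular $\gamma$, the $Z_m$-algebra $\cH^\gamma_m$ is isomorphic to
$\begin{pmatrix}Z_m&Z_m\\ \Delta Z_m&Z_m\end{pmatrix}$.
\end{Lem}

\begin{proof}
As $q+1$ is a unit, we have idempotents $\varepsilon=(S+1)/(q+1)$ and $\varepsilon'=1-\varepsilon$. The formula for $z_1$ gives
$$(q+1)\,\varepsilon U\varepsilon=z_1\varepsilon,\qquad (q+1)\,\varepsilon'U\varepsilon'=-z_1\varepsilon'.$$
Hence $\varepsilon$, $\varepsilon'$, $b=\varepsilon U\varepsilon'$ and $b'=\varepsilon'U\varepsilon$ generate $\cH^\gamma$ over $Z$, so they form a basis. From $U^2=z_2$ we get $bb'=-(q+1)^{-2}\Delta\varepsilon$ and $b'b=-(q+1)^{-2}\Delta\varepsilon'$. Since $\Delta$ is not a zero divisor in $Z_m$, this is the multiplication table of the stated algebra.
\end{proof}

\section{The stacks of Breuil--Kisin modules}

\subsection{Tame types and loop groups}

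\begin{Pt}\label{types}
A \emph{tame type} is a homomorphism $\tau:\boldsymbol{\mu}_n\to\hT$, with $n$ prime to $p$, such that $w(\tau^q)=\tau$ for some $w\in W_0$. Its centralizer $L\subset\hG$ is connected reductive, by Steinberg's theorem. Fix a Borel subgroup $B_L\supset\hT$ of $L$. After multiplying $w$ by an element of the Weyl group $W_L$, we may assume that it normalizes $B_L$. Fix a lift $\dot w\in\hG(\cO)$.

Through the Teichm\"uller character, a character $\chi$ of $\bbT$ is the same as a tame type with $n=q-1$. In that case we take $\dot w=1$, and we have $W_L=W_\chi$.
\end{Pt}

\begin{Pt}
Put $v=u^n$. For an $\cO$-algebra $R$ in which $\varpi$ is nilpotent, set
$$\cL(R):=\prod_{j=0}^{f-1}\Big\{g_j\in\hG(R((u)))\ :\ g_j(\zeta u)=\tau(\zeta)^{r^j}g_j(u)\,\tau(\zeta)^{-r^j}\ \text{ for }\zeta\in\boldsymbol{\mu}_n\Big\}.$$
Let $P\subset\cL$ be the subgroup where all $g_j$ lie in $\hG(R[[u]])$. Evaluation at $u=0$ maps $P$ onto $L^f$. Let $I\subset P$ be the preimage of $B_L^f$. The \emph{Frobenius} is the endomorphism $\varphi$ of $\cL$ given by
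$$\varphi(g)_j=g_{j-1}(u^r)\quad(0<j<f),\qquad\varphi(g)_0=\dot w\,g_{f-1}(u^r)\,\dot w^{-1}.$$
It preserves $P$, $I$ and the constant torus $T:=\hT^f$.

Choose cocharacters $a_j$ of $\hT$ extending $\tau^{r^j}$. Conjugation by $(u^{-a_j})_j$ identifies $\cL(R)$ with $\hG(R((v)))^f$. It identifies $P$ and $I$ with the positive loop groups of a parahoric and an Iwahori group scheme over $\cO[v]$, in the sense of \cite{PZ13}.
\end{Pt}

\subsection{Local models}

\begin{Pt}\label{X}
A \emph{Hodge type} is a family $\lambda=(\lambda_{j,i})$ of dominant cocharacters of $\hT$. We write $\eta$ also for the constant family. Let $Q\in\{I,P\}$.

The \emph{local model} of level $Q$ is the flat closure over $\cO$ of the product of the Schubert varieties of type $\lambda_{j,i}$ at the points $v=\pi_{j,i}$, inside the affine Grassmannian of the group scheme attached to $Q$. It is projective over $\cO$, and its $\varpi$-adic completion is closed in $\cL/Q$. Let $X_Q\subset\cL$ be the preimage of this completion. It is stable under $Q\times Q$. It is affine, say $X_Q=\Spf A_Q$, with $A_Q$ torsion-free and $\varpi$-adically complete. Its universal point $x=(x_j)$ has $x_j\in\hG(A_Q[[u]][1/\cE_j])$.

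For $y=(y_j)\in W_0^f$, the formal scheme $X_Q$ contains the $\cO$-point
$$b_y:=\Big(\prod_i(v-\pi_{j,i})^{y_j\lambda_{j,i}}\Big)_j.$$
Its reduction $\bar b_y$ is the translation by $y\bar\lambda$, where $\bar\lambda:=(\sum_i\lambda_{j,i})_j$.
\end{Pt}

\begin{Th}[Zhu \cite{Zh14}, Pappas--Zhu \cite{PZ13}, Levin {\cite[Th.~4.3.2]{Le16}}]\label{LM}
The special fiber $X_{Q,k}$ is reduced. It is the closure of the union of the double cosets $Q\bar b_yQ$, $y\in W_0^f$.
\end{Th}

The hypothesis of these references is that $p$ does not divide the order of $\pi_1(\hG_{\rm der})$. Here that group is trivial.

\begin{Def}
We set $Y_Q^{\lambda,\tau}:=[X_Q/Q]$, for the action $g\cdot x=g\,x\,\varphi(g)^{-1}$.
\end{Def}

\begin{Pt}\label{cochains}
The element $x$ is the Frobenius matrix of a Breuil--Kisin module with descent datum of type $\tau$, and $g$ is a change of basis. See \cite{PR09,CL18,Hj} for this dictionary and for algebraicity.

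As $X_{Q,m}$ and $Q_m$ are affine, $R\Gamma(Y^{\lambda,\tau}_{Q,m},\cO_Y)$ is the cohomology of the group scheme $Q_m$ with coefficients in $A_Q/\varpi^m$. It is computed by the standard cochain complex, whose terms are flat over $\cO/\varpi^m$.
\end{Pt}

\subsection{The normalized traces of Frobenius}

\begin{Lem}\label{test}
Let $h\in A_Q[1/\varpi]$. If $h(gb_yg')\in\cO$ for all $y$ and all $g,g'\in Q(\cO)$, then $h\in A_Q$. If all these values are zero, then $h=0$.
\end{Lem}

\begin{proof}
If $h\neq0$, write $h=\varpi^ah_0$ with $h_0\in A_Q\setminus\varpi A_Q$. By \ref{LM}, the reduction of $h_0$ is non-zero at some $k$-point $\bar g\bar b_y\bar g'$. Since $Q$ is pro-smooth, $\bar g$ and $\bar g'$ lift to $Q(\cO)$. At the lifted point, $h$ has valuation exactly $a$.
\end{proof}

\begin{Pt}
Since $\cE_j(0)\neq0$, we can evaluate the universal point at $u=0$ and get $x_j(0)\in L(A_Q[1/\varpi])$. If $Q=I$, then $x_j(0)$ lies in $B_L$: apply \ref{test} to the equations of $B_L$.

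For $Q=P$, put $W_Q=W_L$. Let $\Lambda_Q^+$ be the set of dominant weights of $L$, the roots of $B_L$ being the \emph{negative} ones, and let $V_\mu$ be the Weyl module over $\cO$ of highest weight $\mu$. For $Q=I$, put $W_Q=1$ and $\Lambda_Q^+=\Lambda$, and let $V_\mu$ be the character $\mu$ of $B_L$. In both cases the weights of $V_\mu$ lie in the convex hull of $W_Q\mu$.

Let $\Xi_Q:=\{\mu\in\Lambda_Q^+:w\mu=\mu\}$. For $\mu\in\Xi_Q$, let $\iota_\mu$ be the automorphism of $V_\mu$ that is the identity in weight $\mu$ and satisfies $\iota_\mu\, l=(\dot wl\dot w^{-1})\,\iota_\mu$ for all group elements $l$. Define
$$c_{\mu,j}:=\prod_i\pi_{j,i}^{\,n(\mu,\lambda_{j,i})},\qquad c_\mu:=\prod_jc_{\mu,j},\qquad
f_\mu:=c_\mu\Tr\big(x_{f-1}(0)\cdots x_0(0)\,\iota_\mu\mid V_\mu\big).$$
\end{Pt}

\begin{Prop}\label{functions}
Let $\mu\in\Xi_Q$. The matrix coefficients of $c_{\mu,j}\,x_j(0)$ on $V_\mu$ lie in $A_Q$, and $f_\mu$ is a function on $Y_Q^{\lambda,\tau}$. The reductions $\bar f_\mu$, $\mu\in\Xi_Q$, are linearly independent over $k$.
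\end{Prop}

\begin{proof}
By convexity, every weight $\nu$ of $V_\mu$ satisfies $\lan\nu,y_j\lambda_{j,i}\ran\geq-n(\mu,\lambda_{j,i})$. So $c_{\mu,j}\,x_j(0)$ preserves the lattice $V_\mu$ when $x=gb_yg'$. Now apply \ref{test}. Replacing $x$ by $g\cdot x$ conjugates $x_{f-1}(0)\cdots x_0(0)\iota_\mu$ by $g_{f-1}(0)$, so $f_\mu$ is invariant.

Consider a non-trivial linear relation, and let $\mu$ have maximal norm among the indices occurring in it. As the $\lambda_{j,i}$ are all dominant, a single $y\in W_0$ minimizes all the $\lan\mu,y\lambda_{j,i}\ran$. Evaluate the relation at the points $(t,1,\dots,1)\,\bar b_{(y,\dots,y)}$ for $t\in\hT(k)$. We get a relation between characters of $\hT$. The character $\mu$ has non-zero coefficient in $\bar f_\mu$. It is not a weight of any other $V_{\mu'}$ with $|\mu'|\leq|\mu|$. This is a contradiction.
\end{proof}

\section{Demazure functors on the dual affine flag variety}

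In this section and the next, everything is over $k$. Thus $\cL$ is the loop group of $\hG^f$, with Iwahori subgroup $I=T\ltimes I^+$ and finite Weyl group $W:=W_0^f$. We give $X^*(T)=\Lambda^f$ the product Euclidean norm.

\subsection{Convolution}

\begin{Pt}
A \emph{Schubert union} is a finite closed union $X\subset\cL$ of double cosets of $I$, with its reduced structure. The quotient $I\backslash X$ is projective. For a bounded complex $C$ of finite dimensional $I$-modules, put
$$K_X(C):=R\Gamma(I,\,k[X]\otimes C),$$
where $I$ acts on $k[X]$ by left translation. This is the cohomology of the associated complex of vector bundles on $I\backslash X$. Right translation makes it a complex of $I$-modules, with finite dimensional total cohomology.

For a simple affine reflection $s$, let $P_s\supset I$ be the minimal parahoric subgroup. The \emph{Demazure functor} is $D_s:=K_{P_s}$. Let $D_s'$ be the same functor twisted by the ideal of the base point of $I\backslash P_s=\mathbb{P}^1$. There is an exact triangle $D'_sC\to D_sC\to C$.
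\end{Pt}

\begin{Pt}\label{MV}
We use two facts from \cite{Fa03} and \cite[\S\S8--9]{PR08}. First, the Demazure resolution of a Schubert variety has derived direct image of the structure sheaf equal to the structure sheaf. Second, Schubert varieties are compatibly Frobenius split. So intersections of Schubert unions are reduced, and there are exact sequences
$$0\to k[X'\cup X'']\to k[X']\oplus k[X'']\to k[X'\cap X'']\to0.$$
\end{Pt}

\begin{Lem}\label{conv}
For a Schubert union $X$ we have $K_{XP_s}\simeq D_sK_X$ and $K_{P_sX}\simeq K_XD_s$. In both cases, the map to $K_X$ induced by $D_s\to{\rm id}$ is restriction to $X$.
\end{Lem}

\begin{proof}
By base change, it suffices to show that the multiplication maps $X\times^IP_s\to XP_s$ and $P_s\times^IX\to P_sX$ have the direct image property of \ref{MV}. By inversion, it is enough to treat the first.

Suppose that $X$ is irreducible. If $XP_s=X$, the map is a $\mathbb{P}^1$-bundle. Otherwise one Demazure variety resolves both source and target, and \ref{MV} applies.

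In general, write $X=X'\cup X''$ and induct on the number of double cosets, using the exact sequences of \ref{MV}. This works because $X'P_s\cap X''P_s=(X'\cap X'')P_s$. Indeed, a coset $\{y,ys\}$ meets a Bruhat-closed set if and only if its shorter element belongs to that set.
\end{proof}

In particular, if $X$ is irreducible, then $K_X$ is a composite of Demazure functors and of the twist by an element of length zero. Such a twist acts on weights through $W$.

\subsection{Extremal weights}

The \emph{weights} of a complex are the $T$-weights of its cohomology. We say that it has \emph{radius} $\leq\varrho$ if they all have norm $\leq\varrho$. Let $\alpha_s$ be the weight of $T$ on ${\rm Lie}\,P_s/{\rm Lie}\,I$. We let $s$ act on weights by the reflection in $\alpha_s$.

\begin{Lem}\label{fold}
Let $C$ have radius $\leq\varrho$, and let $|\nu|=\varrho$. Then $D_sC$, $D'_sC$ and $K_XC$ have radius $\leq\varrho$. Moreover:
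\begin{itemize}
\item[(i)] If $\nu$ is a weight of $D_s'C$, then $\lan\nu,\alpha_s^\vee\ran<0$, and $\nu$ or $s\nu$ is a weight of $C$.
\item[(ii)] $H^i(D_sC)_\nu\simeq H^i(C)_{\nu^+}$, where $\nu^+\in\{\nu,s\nu\}$ satisfies $\lan\nu^+,\alpha_s^\vee\ran\geq0$.
\item[(iii)] If $\nu$ is a weight of $K_XC$, then it is $W$-conjugate to a weight of $C$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $k_\kappa$ be a character, and put $a=\lan\kappa,\alpha_s^\vee\ran$. The complex $D_s'k_\kappa$ is the cohomology of a line bundle of degree $a-1$ on $\mathbb{P}^1$. Its weights are
$$\kappa-\alpha_s,\dots,s\kappa\ \ \text{ if }a>0,\qquad\text{none if }a=0,\qquad\kappa,\dots,s\kappa-\alpha_s\ \ \text{ if }a<0.$$
The weights strictly between $\kappa$ and $s\kappa$ have norm $<|\kappa|$. By d\'evissage we obtain (i), and the bounds on the radii of $D_s'C$ and $D_sC$.

By (i), the map $D_sC\to C$ is an isomorphism in weight $\nu^+$. The weight multiplicities of the $P_s$-module $H^i(D_sC)$ are $s$-invariant. This gives (ii). The assertions about $K_X$ follow for irreducible $X$, and then for all $X$ by the exact sequences of \ref{MV}.
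\end{proof}

From now on in this section, $X:=X_{I,k}$ is the admissible locus.

\begin{Lem}\label{central}
For every $s$ we have $P_sX=XP_s$. Consequently $K_XD_s'C\simeq D_s'K_XC$.
\end{Lem}

\begin{proof}
The double cosets in $X$ are indexed by the set $\Adm$ of elements $z$ with $z\leq t$ for some translation $t$ in the orbit $W\bar\lambda$. For such $z$ and $t$, either $sz\leq t$, or $sz\leq st=t's$, where $t'=sts$ is in the same orbit. In the second case $sz\leq t'$ or $szs\leq t'$. Thus $s\Adm\subset\Adm\cup\Adm s$, which says that $P_sX\subset XP_s$. The other inclusion is symmetric. By \ref{conv}, both complexes in the statement are then the fiber of the restriction $K_{XP_s}C\to K_XC$.
\end{proof}

\begin{Prop}\label{identity}
For every $\nu$, the only weight of $K_X(k_\nu)$ of norm $\geq|\nu|$ is $\nu$. It occurs once, in degree $0$.
\end{Prop}

\begin{proof}
Fix $\varrho$. Let $\Sigma$ be the finite set of pairs $(\nu,\nu')$ such that $|\nu|=|\nu'|=\varrho$ and $\nu'$ is a weight of $K_X(k_\nu)$. Call a pair \emph{maximal} if it maximizes $|\nu-\nu'|$ on $\Sigma$.

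\emph{Step 1: if $(\nu,\nu')$ is maximal and $\lan\nu,\alpha_s^\vee\ran<0$, then $\lan\nu',\alpha_s^\vee\ran<0$ and $(s\nu,s\nu')$ is maximal.}
The module $D_s'k_{s\nu}$ has the weight $\nu$ once, and its other weights have norm $<\varrho$. By \ref{fold} and \ref{central}, $\nu'$ is therefore a weight of
$$K_XD'_sk_{s\nu}\simeq D'_sK_Xk_{s\nu}.$$
By \ref{fold}(i), we have $\lan\nu',\alpha_s^\vee\ran<0$, and one of $(s\nu,\nu')$, $(s\nu,s\nu')$ lies in $\Sigma$. As $\nu$ and $\nu'$ are strictly on the same side of the hyperplane of $s$, we have $|s\nu-\nu'|>|\nu-\nu'|$. This excludes the first pair.

\emph{Step 2: a maximal pair has $\nu=\nu'$.}
Identify the apartment with $X^*(T)\otimes\mathbb{R}$ in such a way that the $\alpha_s$ are outward normals to the base alcove $\mathfrak a$. Let $z$ be in the affine Weyl group, with linear part $\bar z$. Call the alcove $z\mathfrak a$ \emph{good} if $(\bar z^{-1}\nu,\bar z^{-1}\nu')$ is maximal. The base alcove is good. Suppose that a wall of a good alcove has as outward normal a root $\beta$ with $\lan\nu,\beta^\vee\ran<0$. By Step 1, $\lan\nu',\beta^\vee\ran<0$, and the alcove across that wall is good.

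Follow a half-line in the direction $-\nu$ from a general point of $\mathfrak a$. It meets only good alcoves. For every root $\beta$ with $\lan\nu,\beta^\vee\ran<0$, it leaves some alcove through a wall with outward normal $\beta$. Hence $\lan\nu,\beta^\vee\ran<0$ implies $\lan\nu',\beta^\vee\ran<0$. So any closed Weyl chamber containing $\nu'$ contains $\nu$. Since $\nu'\in W\nu$ by \ref{fold}(iii), we get $\nu'=\nu$. It follows that all pairs in $\Sigma$ are diagonal.

\emph{Step 3: the multiplicity.}
Let $P_0\supset I$ be a parahoric subgroup with reductive quotient $\hG^f$. Let $V$ be the Weyl module of $\hG^f$ with extremal weights $W\nu$, viewed as a $P_0$-module. By Step 2 and d\'evissage, $K_X(k_\nu)_\nu\simeq K_X(V)_\nu$.

We have $D_sV=V$ whenever $P_s\subset P_0$, so $K_X(V)\simeq K_{P_0X}(V)$ by \ref{conv}. By \ref{central}, $P_0X=P_0XP_0$. This is the closure of a single double coset of $P_0$, so it is irreducible. Thus $K_{P_0X}$ is a composite of Demazure functors and a twist. By \ref{fold}(ii), each of these preserves the property of having radius $\leq|\nu|$ and containing each element of $W\nu$ exactly once, in degree $0$. The module $V$ has this property.
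\end{proof}

\begin{Cor}\label{extremal}
Let $Q\in\{I,P\}$ and $|\nu'|\geq|\nu|$. If $\nu\in(\Lambda_Q^+)^f$ and $\nu'\in W_Q^f\nu$, then $K_{X_{Q,k}}(k_\nu)_{\nu'}$ is a line placed in degree $0$. Otherwise it is zero.
\end{Cor}

\begin{proof}
Only $Q=P$ remains. By \ref{LM} and \ref{central}, $X_{P,k}=PXP=PX$. So $K_{X_{P,k}}\simeq K_XK_P$ by \ref{conv}. If $\nu$ is not dominant for $L^f$, choose $P_s\subset P$ with $\lan\nu,\alpha_s^\vee\ran<0$. Then all the weights of $K_Pk_\nu\simeq K_PD_sk_\nu$ have norm $<|\nu|$. If $\nu$ is dominant, then $K_Pk_\nu$ is the induced $L^f$-module of highest weight $\nu$, by Kempf's theorem \cite[II.4.5]{Ja}. In both cases we conclude by \ref{identity}.
\end{proof}

\section{The cohomology at $\bfq=0$}

\subsection{Truncation}

\begin{Pt}
Let $\Gamma:=(I\times I)\rtimes\Gm$, where $\Gm$ rescales $u$. A rational $\Gamma$-module has \emph{first weights} and \emph{second weights}, for the two copies of $T$. It also has a \emph{degree}, normalized so that the coefficients of $u^d$ are functions of degree $d$. Then $k[I]$ lies in degrees $\geq0$.

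We study the $\Gamma$-module $M:=k[X_{Q,k}]$, with $((g,g')h)(x)=h(g^{-1}xg')$. Below, $I^+$ always acts through the first factor. The part of $H^*(I^+,M)$ of first weight $-\nu$ is the cohomology of $K_{X_{Q,k}}(k_\nu)$.

The degrees of $M$ are not bounded below in general, and this prevents a direct degeneration argument. We therefore truncate $M$ first.
\end{Pt}

\begin{Pt}
Fix $\varrho\geq0$. Call a $\Gamma$-module \emph{small} if its first weights have norm $\leq\varrho$. Every $\Gamma$-module $N$ has a largest small submodule $N^{\rm sm}$. The quotient $N/N^{\rm sm}$ has no non-zero small submodule, and neither has its injective hull.

Let $J^0$ be the injective hull of $M/M^{\rm sm}$. Inductively, let $N^i$ be the cokernel of the map into $J^i$, and let $J^{i+1}$ be the injective hull of $N^i/(N^i)^{\rm sm}$. We obtain a complex
$$M_\varrho:=[M\to J^0\to J^1\to\cdots],$$
with $M$ in cohomological degree $0$, and a map $M_\varrho\to M$. The cohomology of $M_\varrho$ is small, and $H^0(M_\varrho)=M^{\rm sm}$.
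\end{Pt}

\begin{Lem}\label{trunc}
\begin{itemize}
\item[(i)] The map $H^*(I^+,M_\varrho)\to H^*(I^+,M)$ is bijective in first weights of norm $\leq\varrho$.
\item[(ii)] There is an integer $d_0$ such that every $H^i(M_\varrho)$ has degrees $\geq d_0$ and second weights of norm $\leq\varrho$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) The $J^i$ are $I^+$-acyclic. Each first weight space of $(J^i)^{I^+}$ is a $\Gamma$-submodule. If the weight has norm $\leq\varrho$, this submodule is small, hence zero.

(ii) There are finitely many $\nu$ with $|\nu|\leq\varrho$. The cohomology of the corresponding complexes $K_{X_{Q,k}}(k_\nu)$ is finite dimensional, so it lies in degrees $\geq d_0$ for some $d_0$. Call a $T\times T\times\Gm$-module \emph{bounded} if it has degrees $\geq d_0$ and second weights of norm $\leq\varrho$. By (i) and \ref{fold}, the abutment of the spectral sequence
$$E_2^{a,i}=H^a(I^+,H^i(M_\varrho))\Rightarrow H^{a+i}(I^+,M_\varrho)$$
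is bounded in first weights of norm $\leq\varrho$.

Put $N=H^i(M_\varrho)$, and assume that $H^c(M_\varrho)$ is bounded for $c<i$. For such $c$, the term $E_2^{a,c}$ is bounded, because it is a subquotient of $H^c(M_\varrho)\otimes k[I^+]^{\otimes a}$. The differentials leaving $E^{0,i}$ land in these rows. Since $N$ is small, it follows that $E_2^{0,i}=N^{I^+}$ is bounded.

Choose a $T\times T\times\Gm$-equivariant projection $N\to N^{I^+}$. Together with the coaction, it gives a map $N\to N^{I^+}\otimes k[I^+]$ that preserves degrees and second weights. This map is $I^+$-equivariant and injective on invariants. It is therefore injective, as $I^+$ is pro-unipotent. So $N$ is bounded.
\end{proof}

\subsection{Degeneration of the Frobenius}

For an endomorphism $\psi$ of $I$, write $H^*_\psi(N)$ for the cohomology of $I$ acting on $N$ through $g\mapsto(g,\psi(g))$. Let $\varphi_0$ be the projection $I\to T$ followed by $\varphi$. Let $\Xi_{Q,\varrho}$ be the set of $\mu\in\Xi_Q$ with $|(\mu,\dots,\mu)|\leq\varrho$.

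\begin{Prop}\label{degen}
For $\psi=\varphi_0$ and for $\psi=\varphi$, the cohomology $H^*_\psi(M_\varrho)$ is concentrated in degree $0$ and has dimension $|\Xi_{Q,\varrho}|$.
\end{Prop}

\begin{proof}
\emph{The case of $\varphi_0$.} As $\varphi_0$ kills $I^+$, the space $H^*_{\varphi_0}(M_\varrho)$ is the sum of the parts of $H^*(I^+,M_\varrho)$ of first weight $-\nu$ and second weight $\nu'$, over the pairs with $\nu=\nu'\circ\varphi$. Composition with $\varphi$ preserves the norm and the set $(\Lambda_Q^+)^f$. By \ref{trunc}(ii), only pairs with $|\nu|=|\nu'|\leq\varrho$ contribute. By \ref{trunc}(i), their contribution is given by \ref{extremal}. It is non-zero exactly when $\nu$ is dominant and $\nu'\in W_Q^f\nu$. In that case $\nu'$ is dominant too, so $\nu'=\nu$. Finally, $\nu=\nu\circ\varphi$ means that $\nu=(\mu,\dots,\mu)$ with $w\mu=\mu$.

\emph{The case of $\varphi$.} For a $\Gamma$-module $N$, the cochain complexes computing $H^*_\varphi(N)$ and $H^*_{\varphi_0}(N)$ have the same terms $C^a(N)=N\otimes k[I]^{\otimes a}$. Their differentials $\partial$ and $\partial_0$ differ only in the face map given by the action on $N$.

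Choose a cocharacter $\xi$ of $T$ that is negative on the roots of $B_L^f$. Let $\kappa\geq0$ bound $\lan\beta,\xi\ran$ for all roots $\beta$ of $\hG^f$, and choose an integer $B>2\kappa$. Grade $C^a(N)$ by
$$\delta:=B\cdot(\text{total degree})+\lan\text{second weight in }N,\ \xi\ran.$$
The differential $\partial_0$ preserves $\delta$. We claim that $\partial-\partial_0$ strictly lowers $\delta$.

By the Iwahori decomposition, $k[I]$ is a polynomial ring over $k[T]$ in variables that are homogeneous for the degree and for conjugation by $T$. Each variable either has degree $0$ and weight a root of $B_L^f$, or has positive degree and weight a root or zero. Consider a term of the second coaction of $N$ that involves a non-constant monomial in these variables, of degree $d$ and weight $\beta$. It adds $\beta$ to the second weight. Pullback by $\varphi$ either kills the monomial or divides its degree by $r$. So the term changes $\delta$ by
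$$-Bd\,(1-1/r)+\lan\beta,\xi\ran.$$
If $d>0$, this is at most $(\kappa-B/2)d<0$. If $d=0$, it is negative by the choice of $\xi$. The terms with constant monomial give $\partial_0$. The claim follows.

Thus the subspaces $C(N)_{\delta\leq c}$ form an increasing exhaustive filtration of $(C(N),\partial)$, with associated graded $(C(N),\partial_0)$. They are exact functors of $N$. Apply them to $M_\varrho$ and pass to total complexes. By \ref{trunc}(ii), for $c\ll0$ we have $C(H^i(M_\varrho))_{\delta\leq c}=0$ for all $i$, so $C(M_\varrho)_{\delta\leq c}$ is acyclic. By the first case, the graded pieces have cohomology only in degree $0$, of total dimension $|\Xi_{Q,\varrho}|$. Induction on $c$ and passage to the union finish the proof.
\end{proof}

\begin{Th}\label{special}
The structure sheaf of the special fiber of $Y_Q^{\lambda,\tau}$ has no higher cohomology. The $\bar f_\mu$, $\mu\in\Xi_Q$, form a basis of its global sections.
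\end{Th}

\begin{proof}
The cohomology in question is $H^*(Q,M)$ for the twisted action. Since $Q/I$ is a flag variety or a point, it equals $H^*(I,M)=H^*_\varphi(M)$, by Kempf's theorem and Frobenius reciprocity.

Any class comes from a finite dimensional $\Gamma$-submodule of $M$. For large $\varrho$ this submodule is small, so its inclusion into $M$ factors through $M_\varrho$. By \ref{degen}, classes of positive degree vanish.

Likewise, $H^0_\varphi(M)$ is the union over $\varrho$ of the spaces $H^0_\varphi(M^{\rm sm})$, which have dimension $|\Xi_{Q,\varrho}|$. Let $\mu\in\Xi_{Q,\varrho}$. Then $\bar f_\mu$ is a linear combination of products over $j$ of reduced matrix coefficients of the $c_{\mu,j}\,x_j(0)$. These products span an $I\times I$-submodule of $M$, whose first weights are among the negatives of the weights of $V_\mu^{\boxtimes f}$. The $\Gamma$-module that it generates is therefore small. So $\bar f_\mu\in H^0_\varphi(M^{\rm sm})$. By \ref{functions} and the dimension count, these elements form a basis.
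\end{proof}

\section{The Bernstein and Satake isomorphisms}

\subsection{The vanishing theorem}

\begin{Th}\label{main}
For all $\lambda$, $\tau$, $Q$ and $m$, the natural map
$$\bigoplus_{\mu\in\Xi_Q}(\cO/\varpi^m)\,f_\mu\longrightarrow R\Gamma(Y_{Q,m}^{\lambda,\tau},\cO_Y)$$
is an isomorphism.
\end{Th}

\begin{proof}
By \ref{cochains}, the cone is a complex of flat $\cO/\varpi^m$-modules. Its $\varpi$-adic filtration is finite, and each graded piece is its reduction modulo $\varpi$. That reduction is acyclic by \ref{special}.
\end{proof}

\subsection{Hecke algebras as rings of functions}

Let $\chi\in\gamma$ be a character of $\bbT$, viewed as a tame type. Let $\Phi:=x_{f-1}(0)\cdots x_0(0)$ be the \emph{crystalline Frobenius}. Using \ref{Vin}, we regard elements of $\cA^\chi$ as class functions on $B_L$, and elements of $Z(\cH^\gamma)=\cA^{W_L}$ as class functions on $L$, with coefficients in $\cO[1/\varpi]$.

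\begin{Th}\label{BS}
Evaluation at $\Phi$ induces isomorphisms of algebras
$$\cA^\chi_m\iso R\Gamma(Y^{\eta,\chi}_{I,m},\cO_Y),\qquad Z(\cH^\gamma)_m\iso R\Gamma(Y^{\eta,\chi}_{P,m},\cO_Y).$$
\end{Th}

\begin{proof}
Here $\Xi_Q=\Lambda_Q^+$ and $\iota_\mu=1$, and $c_\mu$ is a unit multiple of $\bfq^{n(\mu,\eta)}$. Evaluation at $\Phi$ is a ring homomorphism to $A_Q[1/\varpi]$. It sends $\bfq^{n(\mu,\eta)}\,{\rm ch}\,V_\mu$ to a unit multiple of $f_\mu$. By \ref{main}, it remains to see that these elements form a basis of $\cA^{W_Q}$.

The $W_Q$-orbit sums of the $E(\mu)$ form a basis. Every weight $\nu$ of $V_\mu$ satisfies $n(\nu,\eta)\leq n(\mu,\eta)$. So the transition matrix is unitriangular with entries in $\cO$.
\end{proof}

\begin{Cor}\label{fibers}
Let $\Pi:Y^{\eta,\chi}_{P,m}\to\Spec Z(\cH^\gamma)_m$ be the resulting morphism. Then $\Pi^*$ is fully faithful on perfect complexes. The fiber of $\Pi$ over every character $Z(\cH^\gamma)\to k$ is non-empty and connected.
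\end{Cor}

\begin{proof}
The map $C\to R\Gamma(\Pi^*C)$ is an isomorphism for the free module of rank one, hence for every perfect $C$. This gives full faithfulness.

Let $C$ be the Koszul algebra on generators of the kernel of the character. The support of $\Pi^*C$ is the fiber, and $H^0R\Gamma(\Pi^*C)=H^0(C)=k$. An empty fiber would make this ring zero. A disconnected fiber would give it a non-trivial idempotent.
\end{proof}

\section{The categorical correspondence for $GL_2$}

Let $\bfG=GL_2$, and let $F$ have characteristic $0$. Fix $m$ and $\chi\in\gamma$, and write $Y:=Y_{P,m}^{\eta,\chi}$. It is an algebraic stack of finite type over $\cO/\varpi^m$.

\subsection{The monodromy operator}

\begin{Pt}
Assume that $\gamma$ is non-regular, so that $L=GL_2$. Then $x_j\in\Mat_2(A_P[[v]])$, and $\det x_j$ is a unit multiple of $\cE_j$. Hence $\theta_j:=p/\det x_j(0)$ is a unit of $A_P$. By \ref{BS}, we have $z_1=\Tr\Phi$ and $z_2=q^{-1}\det\Phi$.

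A \emph{monodromy operator} is a family $(N_j)_{j\in\Z/f}$ of $2\times2$ matrices with
$$N_j=\theta_j\,x_j(0)\,N_{j-1}\,x_j(0)^{\rm adj},$$
where ${\rm adj}$ denotes the adjugate. This is an integral form of the relation $N\varphi=p\varphi N$. The family is determined by $N:=N_{f-1}$, subject to
$$N=\Theta(N),\qquad\Theta(N):=z_2^{-1}\,\Phi N\Phi^{\rm adj}.$$
Let $P$ act on $N_j$ through conjugation by $g_j(0)$. We obtain a stack $Y^{\rm st}$ of pairs $(x,N)$. It is affine over $Y$, and contains $Y$ as the locus $N=0$. The group $\Gm$ acts on it by rescaling $N$.
\end{Pt}

\begin{Lem}\label{st}
The function $\Delta$ is not a zero divisor on $Y$. Locally on $Y$ for the smooth topology, $Y^{\rm st}$ is the spectrum of the graded algebra $\cO_Y[t]/(\Delta t)$, with $t$ in degree $1$.
\end{Lem}

\begin{proof}
By \ref{LM}, the scheme $X_{P,k}$ is integral. By \ref{BS}, $\Delta$ is non-zero on it. The first claim follows by flatness over $\cO/\varpi^m$.

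If $a,b$ are the eigenvalues of $\Phi$, those of $\Theta$ are $q$, $q$, $a^2/z_2$ and $b^2/z_2$. So
$$\det(1-\Theta)=-(1-q)^2z_2^{-1}\Delta.$$
Where $\Delta$ is invertible, we get $N=0$, as required. The rest of $Y$ lies in the open locus where $z_1$ is invertible. There the polynomial $X^2-z_1X+qz_2$ has a unit root $a$ and a nilpotent root $b$, since $q$ is nilpotent. Let $\ell_a$ and $\ell_b$ be the eigenlines of $\Phi$. They split $\Mat_2$ into four lines. On three of them $\Theta$ is nilpotent, so the corresponding components of $N$ vanish. On $\Hom(\ell_b,\ell_a)$, the operator $1-\Theta$ is $1-a^2/z_2$, which is a unit multiple of $\Delta$.
\end{proof}

\subsection{The Springer sheaf}

\begin{Def}
If $\gamma$ is regular, set $\cY^\gamma_m:=Y$ and $\cS^\gamma:=\cO_Y^{\oplus2}$. If $\gamma$ is non-regular, set
$$\cY^\gamma_m:=[Y^{\rm st}/\Gm],\qquad\cS^\gamma:=\cO_Y\oplus\cO_{Y^{\rm st}}.$$
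\end{Def}

The second sheaf is modelled on the one used in characteristic $0$ in \cite{He23}. We write $\IndCoh$ for the ind-completion of the bounded derived category of coherent sheaves.

\begin{Th}\label{cat}
The algebra $\REnd(\cS^\gamma)$ is concentrated in degree $0$, and it is isomorphic to $\cH^\gamma_m$. The center acts through the functions of \ref{BS}. Consequently there is a fully faithful, colimit preserving functor
$$D(\cH^\gamma_m)\longrightarrow\IndCoh(\cY^\gamma_m)$$
that sends the free module of rank one to $\cS^\gamma$.
\end{Th}

\begin{proof}
If $\gamma$ is regular, then $\REnd(\cS^\gamma)=\Mat_2(Z(\cH^\gamma)_m)$ by \ref{BS}, and we apply \ref{GL2}.

Let $\gamma$ be non-regular. To compute $\REnd(\cS^\gamma)$, we push the derived sheaf of endomorphisms forward to $Y$, take its part of degree $0$ for $\Gm$, and apply $R\Gamma(Y,-)$. By \ref{st}, the local situation is $B=R[t]/(\Delta t)$, with $\Delta$ not a zero divisor in $R$. The graded $B$-module $R$ has the free resolution
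$$\cdots\longrightarrow B(-2)\stackrel{\Delta}{\longrightarrow}B(-2)\stackrel{t}{\longrightarrow}B(-1)\stackrel{\Delta}{\longrightarrow}B(-1)\stackrel{t}{\longrightarrow}B.$$
So the degree $0$ parts of $R\Hom_B(B,B)$, $R\Hom_B(B,R)$ and $R\Hom_B(R,R)$ are all equal to $R$. That of $R\Hom_B(R,B)$ is the complex
$$R\longrightarrow R/\Delta\stackrel{0}{\longrightarrow}R/\Delta\stackrel{1}{\longrightarrow}R/\Delta\stackrel{0}{\longrightarrow}\cdots,$$
whose only cohomology is $\Delta R$, in degree $0$. These identifications are given by evaluation at $1$, so they glue and respect composition. We obtain
$$\REnd(\cS^\gamma)=R\Gamma\left(Y,\begin{pmatrix}\cO_Y&\cO_Y\\ \Delta\cO_Y&\cO_Y\end{pmatrix}\right).$$
As $\Delta\cO_Y\simeq\cO_Y$, this is $\cH^\gamma_m$, by \ref{BS} and \ref{order}.

In both cases the algebra is isomorphic to its opposite, by reflection of matrices in the antidiagonal. The thick subcategory generated by $\cS^\gamma$ is therefore equivalent to the category of perfect $\cH_m^\gamma$-modules. Passing to ind-completions gives the functor.
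\end{proof}

\end{document}
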